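\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{cremarks}[theorem]{Concluding remarks}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\XX{\mathbb X}\def\DD{\mathbb D}\def\PP{\mathbb P}
\def\sF{\mathsf F}\def\sE{\mathsf E}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fl{\mathfrak l}
\def\fp{\mathfrak p}\def\fu{\mathfrak u}
\def\G{\Gamma}\def\bb{\mathrm{bb}}\def\bs{\backslash}\def\pt{\bullet}
\def\ii{\sqrt{-1}}
\DeclareMathOperator{\gp}{gp}\DeclareMathOperator{\ch}{ch}
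\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Goresky-Pardon classes and their Hodge structure]{The mixed Hodge structure generated by the Goresky-Pardon Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35, 32S35, 19F27}

\begin{abstract}
Goresky and Pardon lifted the Chern classes of automorphic bundles to the complex cohomology of a Baily-Borel compactification, and Looijenga showed that these lifts exhibit Tate extensions in the stable cohomology of $\cA_g^\bb$. We determine the algebra and the mixed Hodge structure that the lifts generate on an arbitrary Baily-Borel compactification, in all degrees. It is built from the cohomology of the compact duals of the boundary components and from weight zero classes dual to $K$-groups of number rings, and its extension classes are regulators. In particular, every automorphic Chern class has a canonical rational lift, and we can say exactly when this is the lift of Goresky and Pardon.
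\end{abstract}
\maketitle

\section{Introduction}
Let $X=\G\bs\XX$ be a locally symmetric variety and $X^\bb$ its Baily-Borel compactification. An automorphic vector bundle on $X$ need not extend to $X^\bb$, but Goresky and Pardon \cite{gp} showed that its Chern classes have canonical lifts to $H^\pt(X^\bb;\CC)$, and they asked whether these are rational. Looijenga \cite{lo} proved that the lift of $c_k$ has Hodge level $\ge k$, and that the answer is negative for $\cA_g$. When $g\gg r\ge1$, the lift of $\ch_{2r+1}$ of the Hodge bundle has rational real part and nonzero imaginary part, and it exhibits an extension of $\QQ(-2r-1)$ by $\QQ(0)$ with period $\zeta(2r+1)$. Here we treat every locally symmetric variety, the exceptional ones included, and we assume no stable range. We determine the smallest $\QQ$-subalgebra $\cH\subseteq H^\pt(X^\bb;\QQ)$ whose complexification contains the Goresky-Pardon classes, together with its mixed Hodge structure.

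There are three results. The first (Theorem \ref{thm:level}) is a short preliminary: the Hodge level theorem of \cite{lo} holds without its hypothesis that a stratified resolution exists.

The second is our main result, Theorem \ref{thm:main}. Suppose that the group is $\QQ$-simple of $\QQ$-rank $s$, and let $R=R_0,R_1,\dots,R_s$ be the rational cohomology rings of the compact duals of $\XX$ and of its successive rational boundary components. The Goresky-Pardon classes define a ring embedding $\gp:R_\CC\to H^\pt(X^\bb;\CC)$. For suitable generators $q$ of $R$, the real part of $\gp(q)$ is rational and the imaginary part is a regulator. These imaginary parts span the real points of a $\QQ$-vector space $Y$ of weight zero, dual to a sum of eigenspaces in $K$-groups of number rings. The space $Y$ has a second grading, by \emph{length}, and
\[
\cH\cong\bigoplus_{m=0}^s\Sym(Y)_m\otimes R_m ,
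\]
where $\Sym(Y)_m$ is the part of total length $m$. The weight of an element is the degree of its second factor.

The third result consists of applications (Section \ref{sect:appl}). We decide for each Goresky-Pardon class whether it is rational. We also settle the possibility, left open in \cite{lo}, that its real part is always rational: this is true for the generators and false for their products. For $\cA_g$ we find all relations among the stable classes in $H^\pt(\cA_g^\bb)$. Theorem \ref{thm:main} further answers three other questions raised in the introduction of \cite{gp}: Euler classes can be lifted, the lifts vanish for flat automorphic bundles, and the surjection onto the cohomology of the compact dual considered there has a natural splitting.

\smallskip
We end with the relation to other work. The stable cohomology of $\cA_g^\bb$ is due to Charney and Lee \cite{cl}, and its weights to Chen and Looijenga \cite{chl}. As reported in \cite{lo}, Nair determined the stable extension by another method; in \cite{na} he studies Chern classes on the reductive Borel-Serre compactification, to which the bundles do extend. Outside the stable range, the extension given by $\zeta(3)$ was found in genus $3$ by Brown, Chan, Galatius and Payne \cite{bcgp}. Genus $4$ and $5$ were treated by Pal and Payne \cite{pp} and by Ji and Payne \cite{jp}. For Hilbert modular varieties, extensions given by units were found by Caspar \cite{ca}, following Harder, and by Davidescu and Scholl \cite{ds} and Silliman \cite{si}; this corresponds to our case $s=k=1$.

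The reading of the imaginary part as a Cheeger-Simons class comes from \cite{lo}. Our simplicial model and the bar construction in Section \ref{sect:rat} are in the spirit of \cite{cl,chl}, and our complex of invariant forms is a relative of Franke's model \cite{fr} for Hecke-trivial cohomology. In place of Eisenstein series we use Margulis' thickening argument for expanding horospheres. Rational structures come from the theorem of Borel and Yang \cite{by}.

\section{The Hodge level of basic forms}
Let $W$ be a compact complex algebraic variety with a stratification and a system of holomorphic retractions $\rho_S$ in the sense of \cite[\S2]{lo}. So $\rho_S$ retracts a neighborhood of the stratum $S$ onto $S$, and $\rho_S\rho_{S'}=\rho_S$ near $S$ if $S\subseteq\overline{S'}$. A \emph{basic form} is a family of smooth forms $\omega_S$ on the strata with $\omega_{S'}=\rho_S^*\omega_S$ near $S$. The basic forms make up a fine resolution of $\CC_W$ (\cite[\S4]{gp}, \cite[\S2]{lo}).

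\begin{theorem}\label{thm:level}
A closed basic form of Hodge level $\ge k$ defines a class in $F^kH^\pt(W;\CC)$. In particular, \cite[Theorem 2.8]{lo} holds without the assumption that there is a stratified resolution.
\end{theorem}
\begin{proof}
Let $f:V\to W$ be a holomorphic map from a complex manifold. Near a point that maps to $S$, put $f^*\omega:=(\rho_Sf)^*\omega_S$. Since $\rho_S\rho_{S'}=\rho_S$, these local forms agree. They define a smooth form on $V$, functorially in $V$, which has Hodge level $\ge k$ if $\omega$ has. Apply this to the terms of any proper hypercovering of $W$ by smooth projective varieties. We obtain a morphism of resolutions of the constant sheaf that takes $\omega$ to a cocycle in the $k$th step of the Hodge filtration of the simplicial De Rham complex. That filtration defines $F^kH^\pt(W;\CC)$ \cite{de}.
\end{proof}

\section{Chern classes on a Baily-Borel compactification}

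\subsection*{Review of the boundary}
Our references are \cite{bb} and \cite[Ch.~II, III]{amrt}. A finite covering induces an injection on rational cohomology that is compatible with the constructions below. So we may shrink $\G$ at will, and we assume it to be neat. By the K\"unneth formula we may also assume that $\XX$ is the symmetric space of a simply connected, almost $\QQ$-simple group $G$ of $\QQ$-rank $s\ge1$ (for $s=0$, $X$ is compact). We use the same letter for a $\QQ$-group and its real points. Then $G$ is obtained by restriction of scalars from a totally real field $\sF$, and $\XX=\prod_\sigma\XX_\sigma$, where $\sigma$ runs over the real places of $\sF$ and $\XX_\sigma$ is irreducible.

Let $\mathscr P$ consist of $G$ and its maximal proper $\QQ$-parabolic subgroups. For $P\in\mathscr P$ we have the boundary component $\XX(P)\subseteq\XX^\bb$ and the holomorphic projection $\rho_P:\XX\to\XX(P)$. We write $P\le Q$ if $\XX(Q)\subseteq\overline{\XX(P)}$. The $\rho_P$ define a system of retractions on $X^\bb$.

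Fix a maximal $\QQ$-split torus $A$. Its roots are $\pm\chi_a\pm\chi_b$ and possibly $\pm\chi_a$, with $1\le a,b\le s$. For $0\le i\le j\le s$, let $\fu_{ij}^\pm$ be the sum of the root spaces of the $\pm(\chi_a+\chi_b)$ with $i<a,b\le j$. Let $L_{ij}\subseteq G_{ij}$ be the connected $\QQ$-groups with Lie algebras
\[
\fl_{ij}=[\fu^+_{ij},\fu^-_{ij}],\qquad \fg_{ij}=\fu_{ij}^-\oplus\fl_{ij}\oplus\fu_{ij}^+ .
\]
The symmetric space of $L_{ij}$ is a self-adjoint cone $C_{ij}\subseteq\fu^+_{ij}$, and that of $G_{ij}$ is the tube domain $\XX_{ij}$ over $C_{ij}$. For $i<j$ the group $G_{ij}$ is almost $\QQ$-simple of rank $j-i$. The cone $C_{ij}$ has one irreducible factor for each $\sigma$, whose type depends only on $j-i$.

Let $G_j$ be the connected centralizer of $G_{0j}$, and $\XX_j$ its symmetric space. Let $a_j\in\operatorname{Lie}A$ be the element on which $\chi_a$ is $1$ for $a\le j$ and $0$ otherwise. It defines a parabolic subgroup $P_j\in\mathscr P$ with Levi algebra $\fl_{0j}\oplus\fg_j$, and $\XX(P_j)\cong\XX_j$. Every chain in $\mathscr P$ is $G(\QQ)$-conjugate to a unique subchain of $G=P_0<\dots<P_s$. The normal subgroup $P_j^\ell=R_u(P_j)L_{0j}$ of $P_j$ acts trivially on $\XX(P_j)$, and $P^\ell\subseteq Q^\ell$ if $P\le Q$. We put
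\[
R_j:=H^\pt(\check\XX_j;\QQ),\qquad R:=R_0,
\]
where the accent denotes the compact dual.

Choose $x\in\XX$ whose Cartan involution $\Theta$ inverts $A$ and corresponds to a rational point of $C_{01}\times\dots\times C_{s-1,s}$. Then $\Theta$ is defined over $\QQ$ on $G_{0s}$, and $\fu^+_{0s}$ becomes a simple Jordan algebra with center $\sF$. Let $K$ be the stabilizer of $x$. Write $\eta=\eta_-+\eta_\fk+\eta_+$ according to $\fg_\CC=\fp^-\oplus\fk_\CC\oplus\fp^+$. We have $a_j=e_j+\bar e_j$ with $e_j\in\fp^+$, and $(h_j=[e_j,\bar e_j],e_j,\bar e_j)$ is an $\mathfrak{sl}_2$-triple. The weights of $h_j$ lie in $\{0,1,2\}$ on $\fp^+$ and in $\{0,\pm1\}$ on $\fk_\CC$. The Cayley transform
\[
\kappa_j=\Ad\big(\exp(e_j/2)\exp(-\bar e_j)\big)
\]
takes $a_j$ to $h_j$, fixes $\fg_j$ and maps $\fl_{0j,\CC}$ onto $(\fk\cap\fg_{0j})_\CC$. For $\eta\in\operatorname{Lie}P_j$, the element $\kappa_j\eta$ has $h_j$-weights $\ge0$. Since $\operatorname{ad}e_j$ raises weights by $2$, it follows that
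\begin{equation}\label{eq:cayley}
\eta_\fk-[\bar e_j,\eta_+]=(\Ad(\exp(-\bar e_j))\eta)_\fk=(\kappa_j\eta)_\fk .
\end{equation}
So the $\kappa_j$ restrict to a single map $\kappa$ on $\fl_{0s}$. It is the identity on $\fl_{0s}\cap\fk$ and takes the $(-1)$-eigenspace of $\Theta$ into $\ii\,\fk$.

\subsection*{The Goresky-Pardon classes}
We view $f\in H^{2k}(BK;\QQ)$ as an invariant polynomial of degree $k$ on $\fk_\CC$. It is normalized so that its value $f(\nabla')$ on the curvature of a connection $\nabla'$ represents the characteristic class. The ring $R$ is the quotient of $H^\pt(BK;\QQ)$ by the ideal generated by the $G$-invariant polynomials of positive degree.

Let $\eta$ now denote the Maurer-Cartan form of $G$. Then $\eta_\fk$ is the invariant connection $\nabla$ on $G\times_KK_\CC$, and $f\mapsto f(\nabla)$ identifies $R_\RR$ with the algebra of $G$-invariant forms on $\XX$. A section $\xi$ of $G\times_K\fp^-$ defines a connection $\nabla^\xi$ with connection form
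\[
\eta_\fk-[\xi,\eta_+].
\]
It is of type $(1,0)$. Let $\xi_{P_j}$ be the $P_j$-invariant section with value $\bar e_j$ at $x$, and define $\xi_P$ for all $P\in\mathscr P$ by conjugation. For $Q\ge P$ there is a similar section $\xi_{Q/P}$ on $\XX(P)$, and $\xi_Q-\xi_P$ is its lift to $\XX$.

\begin{lemma}\label{lem:induced}
Let $P=P_j$. Let $\xi=\sum_{Q\ge P}t_Q\xi_Q$ and $\xi'=\sum_{Q\ge P}t_Q\xi_{Q/P}$, where the $t_Q$ are finitely many functions with sum $1$ on the product of $\XX(P)$ with a parameter manifold. The connection form of $\nabla^\xi$, restricted to $P$, has $h_j$-weights $\ge0$. Its weight zero part is the sum of $\kappa(\eta_{\fl_{0j}})$ and the pull-back of the connection form of $\nabla^{\xi'}$. Hence $f(\nabla^\xi)=\rho_P^*f(\nabla^{\xi'})$.
\end{lemma}
\begin{proof}
On $P$ we have $\xi=\bar e_j+\xi'$, where $\xi'$ takes values in $\fg_{j,\CC}$ and so has weight zero. The weights of $\eta_+$ are $\ge0$, and its weight zero part is $(\eta_{\fg_j})_+$. The first two assertions therefore follow from \eqref{eq:cayley}. An invariant polynomial on a parabolic subalgebra factors through the Levi quotient. The form $\eta_{\fl_{0j}}$ satisfies the Maurer-Cartan equation and so contributes no curvature.
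\end{proof}

By reduction theory we can choose, $\G$-equivariantly, open neighborhoods $U_P$ of $\XX(P)$ in $\bigcup_{Q\le P}\XX(Q)$ such that $U_P\cap U_Q=\emptyset$ unless $P$ and $Q$ are comparable (lift the tubular neighborhoods used in \cite{gp}). Take an equivariant basic partition of unity $(\phi_P)$ subordinate to $(U_P)$ and put $\xi=\sum\phi_P\xi_P$. By Lemma \ref{lem:induced}, $f(\nabla^\xi)$ is a closed basic form on $X^\bb$. Its class is denoted by $\gp(f)$, and Theorem \ref{thm:level} shows that $\gp(f)\in F^kH^{2k}(X^\bb;\CC)$.

Consider the connections that have, near each boundary point, the shape described in Lemma \ref{lem:induced}, for some connection on the boundary component. They form an affine space, so by the usual homotopy they all give the same class. The patched connection of \cite[\S\S10, 11]{gp} is of this kind, since it is a convex combination of parabolically induced connections with basic coefficients. So the $\gp(f)$ are the Goresky-Pardon classes. By \cite{gp} they pull back to the Chern classes of Mumford's extensions \cite{mu} on a toroidal resolution.

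Let $X_{ij}$ and $X_j$ be sufficiently small arithmetic quotients of $\XX_{ij}$ and $\XX_j$. The inclusion $\XX_{0m}\times\XX_m\subseteq\XX$ induces a morphism $\iota_m:X_{0m}^\bb\times X_m^\bb\to X^\bb$ \cite{kk}.

\begin{lemma}\label{lem:restr}
If $f$ restricts to $\sum f'\otimes f''$, then $\iota_m^*\gp(f)=\sum\gp(f')\otimes\gp(f'')$.
\end{lemma}
\begin{proof}
A boundary component $P'$ of the subdomain lies in a boundary component $P$ of $\XX$ defined by the same $\mathfrak{sl}_2$-triple, and $\xi_P$ and $\rho_P$ restrict to $\xi_{P'}$ and $\rho_{P'}$. So both sides are given by sections that have the form $\sum_{Q\ge P}t_Q\xi_Q$, with basic $t_Q$, near each point of the component $P'$. The same is true along the linear homotopy between them, and Lemma \ref{lem:induced} applies.
\end{proof}

\subsection*{Additive generators}
The constructions above also make sense over $\RR$. A boundary component of an irreducible domain $\DD$ thus determines a subdomain $\DD'\times\DD''\subseteq\DD$. Here $\DD''$ is a copy of the boundary component, and $\DD'$ is the tube over a cone $C$, the symmetric space of a group $L$.

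Let $\vartheta$ be the $\Theta$-odd part of the Maurer-Cartan form of $L$. The connection $\eta_\fk+u\vartheta$ on $[0,1]\times C$ has curvature $\Omega=du\wedge\vartheta+\frac12(u^2-1)[\vartheta,\vartheta]$. An invariant polynomial $f$ of degree $k>0$ vanishes on $[\vartheta,\vartheta]$ by the Jacobi identity. Hence
\begin{equation}\label{eq:beta}
f(\kappa\Omega)=\ii\;w_k(u)\,du\wedge\beta_C(f),
\end{equation}
where $w_k$ is the multiple of $(1-u^2)^{k-1}$ with integral $1$ over $[0,1]$. Here $\beta_C(f)$ is a real invariant $(2k-1)$-form on $C$, the \emph{Borel form} of $f$.

The map $\beta_C$ kills decomposable polynomials and those for which $f\circ\kappa$ is $\Theta$-even. As $\Theta$ is an inner automorphism of the group of $\DD'$, it therefore factors through $H^\pt(\check\DD')$. It is injective on the $\Theta$-odd indecomposable invariants of $\fl$. Indeed, let $\omega$ be the primitive class of $\fl$ attached to such an invariant. Up to a nonzero factor, the Borel form is the pull-back of $\omega$ under $g\mapsto g\Theta(g)^{-1}$, and this pull-back has the class $\omega-\Theta^*\omega=2\omega$. The odd indecomposables have dimension at most one in each degree, and the set $\cE(C)$ of degrees in which they occur is as follows.
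\[
\begin{array}{l|l}
C&\cE(C)\\ \hline
\text{real symmetric $m\times m$ matrices}&k\le m,\ k\text{ odd}\\
\text{complex Hermitian $m\times m$ matrices}&k\le m\\
\text{quaternionic Hermitian $m\times m$ matrices}&k<2m,\ k\text{ odd}\\
\text{Lorentz cone in $\RR^n$, $n\ge3$}&1,\text{ and $n/2$ if $n$ is even}\\
\text{exceptional cone}&1,\ 5,\ 9
\end{array}
\]
We call $q\in H^{2k}(\check\DD)$ \emph{additive} if its restriction to every $\check\DD'\times\check\DD''$ has the form $q'\otimes1+1\otimes q''$. The restrictions $q'$ and $q''$ are then additive as well.

\begin{lemma}\label{lem:gens}
The ring $H^\pt(\check\DD;\QQ)$ is generated by additive classes $q_k\in H^{2k}$, where $k$ runs over $\cE(C)$ for the largest cone $C$ of $\DD$. For every boundary component, the restriction to $\check\DD''$ is onto, and $\beta_C(q_k)\ne0$ if and only if $k\in\cE(C)$.
\end{lemma}
\begin{proof}
We take for $q_1$ the class that has degree one on a line. For the ordinary, Lagrangian and spinor Grassmannians, take $q_k=\ch_k$ of the tautological bundle. It restricts to the direct sum of the tautological bundles of the two factors, and the assertions are clear. For a quadric of dimension $n\ge5$, add the Euler class of the $\mathrm{SO}(n)$-bundle if $n$ is even. It corresponds to the Pfaffian and vanishes on $\PP^1\times\PP^1$.

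For $E_6$ the ring has generators of degree $2,8$, and for $E_7$ of degree $2,10,18$ \cite{tw,wa}. For $q_4$ we take the fourth power sum of $\mathfrak{so}_{10}\subseteq\fk$, and for $q_5,q_9$ basic invariants of $\mathfrak e_6\subseteq\fk$. The only products to consider are $\PP^1\times\PP^5$, respectively $\PP^1$ times a quadric of dimension $10$. In the relevant degrees the mixed K\"unneth component has dimension one and is reached by $q_1^k$. So subtracting a multiple of $q_1^k$ makes $q_k$ additive, without changing its Borel forms.

For $E_6$, the Cartan involution of $\mathfrak{so}(1,7)$ exchanges the vector representation of $\mathfrak{so}_8\subseteq\mathfrak{so}_{10}$ with a half-spin representation. These have different fourth power sums, so $q_4$ has a nonzero odd part. For $E_7$, the invariants $q_5,q_9$ are odd for the outer involution of $\mathfrak e_6$, and $q_5$ restricts to a nonzero multiple of the Pfaffian of $\mathfrak{so}_{10}$. The last fact also gives the surjectivity for the quadric.
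\end{proof}

\subsection*{The main theorem}
Let $q_{k,\sigma}\in R$ be the generators that come from $\XX_\sigma$. We write $\beta_{ij}$ for $\beta_{C_{ij}}$, and $\cE(C_{ij})$ for the set attached to any irreducible factor of $C_{ij}$. Put $\cE=\cE(C_{0s})$. The \emph{length} $\ell(k)$ of $k\in\cE$ is the least $m$ with $k\in\cE(C_{0m})$. Thus $\beta_{ij}(q_{k,\sigma})\neq0$ if and only if $k\in\cE$ and $j-i\ge\ell(k)$.

For a number field $\sE$ and an embedding $\tau:\sE\to\CC$, let $b_\tau:K_{2k-1}(\sE)\to\RR$ be the imaginary part of $(2\pi\ii)^{-k}$ times Beilinson's regulator $K_{2k-1}(\sE)\to\CC/\QQ(k)$.

\begin{theorem}\label{thm:main}
Let $\cH$ be the smallest $\QQ$-subalgebra of $H^\pt(X^\bb;\QQ)$ whose complexification contains the Goresky-Pardon classes.
\begin{enumerate}
\item[(i)] The map $\gp$ induces a ring embedding $R_\CC\to H^\pt(X^\bb;\CC)$. There is a canonical ring embedding $R\to H^\pt(X^\bb;\QQ)$, $f\mapsto\tilde f$, which lifts the characteristic classes of $X$ and satisfies $\tilde q_{k,\sigma}=\re\gp(q_{k,\sigma})$.
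\item[(ii)] The class $y_{k,\sigma}:=\im\gp(q_{k,\sigma})$ is zero if $k\notin\cE$. For $k\in\cE$ the $y_{k,\sigma}$ span the real points of a subspace $Y_k\subseteq W_0H^{2k}(X^\bb;\QQ)$. The only linear relation among them is $\sum_\sigma y_{1,\sigma}=0$.
\item[(iii)] Give $Y_k$ length $\ell(k)$ and put $Y=\bigoplus_{k\in\cE}Y_k$. Then $u\otimes f\mapsto u\tilde f$ induces an isomorphism
\[
\bigoplus_{m=0}^s\Sym(Y)_m\otimes R_m\xrightarrow{\ \cong\ }\cH ,
\]
and products of length $>s$ vanish. The algebra $\cH$ is a mixed Hodge substructure. Its subspace $W_{2p}$ is spanned by the $u\tilde f$ with $\deg f\le2p$, and $F^p$ by the $u\gp(f)$ with $\deg f\ge2p$.
\item[(iv)] For $k\in\cE$ there are an extension $\sE/\sF$ of degree $\le2$, a character $\chi$ of its Galois group, and an isomorphism
\[
Y_k^\vee\cong\big(K_{2k-1}(\cO_\sE)\otimes\QQ\big)^\chi
\]
that takes $y_{k,\sigma}$ to a nonzero rational multiple of $b_\tau$, where $\tau$ extends $\sigma$. If $k=1$ or $L_{0s}$ comes from a split $\sF$-group, then $\sE=\sF$.
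\end{enumerate}
\end{theorem}

The proof occupies the next three sections.

\section{A model made of invariant forms}
Consider the semi-simplicial manifold
\[
\mathsf X_n=\G\bs\bigsqcup_{Q_0<\dots<Q_n}\XX(Q_0),
\]
whose $0$th face map is given by $\rho_{Q_1}$. The functions $\phi_P$ and the retractions define a map $\phi:X^\bb\to|\mathsf X_\pt|$. It pulls back simplicial forms in the sense of Dupont \cite{du} to basic forms. Let $\cI$ be the algebra of real simplicial forms whose components on the $\Delta^n\times\XX(Q_0)$ are $G(\QQ)$-equivariant and invariant under the real groups $Q_0\cap\dots\cap Q_n$. By Lemma \ref{lem:induced} the forms
\begin{equation}\label{eq:simp}
f(\nabla^{\xi}),\qquad \xi=\textstyle\sum_jt_j\xi_{Q_j/Q_0},\quad (t_0,\dots,t_n)\in\Delta^n,
\end{equation}
define a cocycle in $\cI_\CC$, and its pull-back along $\phi$ represents $\gp(f)$.

For $I=\{i_0<\dots<i_n\}\subseteq\{0,\dots,s\}$ put $P_I=\bigcap_{i\in I}P_i$ and
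\[
H_I=L_{i_0i_1}\times\dots\times L_{i_{n-1}i_n}\times G_{i_n},\qquad
S_I=C_{i_0i_1}\times\dots\times C_{i_{n-1}i_n}\times\XX_{i_n}.
\]
Up to isogeny and compact factors, $H_I$ is a Levi subgroup of $P_I/P_{i_0}^\ell$, and $S_I\subseteq\XX(P_{i_0})$ is its symmetric space. These pairs form a semi-simplicial diagram: the $0$th face map drops the first factor and the others multiply adjacent factors.

Let $\cM_I$ be the algebra of forms on $S_I$ that are invariant under the identity component of $H_I$. These forms are closed, and $\cM_I=\cL_I\otimes R_{i_n}$, where $\cL_I$ consists of the invariant forms on the product of cones. So $\cM=\bigoplus_I\cM_I$ is a differential algebra for the alternating sum of the face maps and the Alexander-Whitney product. Its cohomology is graded by the \emph{simplicial degree} $n$, and $\cL=\bigoplus_I\cL_I$ is a subalgebra. By \eqref{eq:beta} with $u=0$, the restriction from $\XX_i$ to $C_{ij}\times\XX_j$ is $f\mapsto1\otimes f|_{\check\XX_j}$. Hence $f\in R$ defines a cocycle
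\[
\tilde f:=(f|_{\check\XX_i})_i\in\cM
\]
of simplicial degree zero, and $f\mapsto\tilde f$ is multiplicative.

The real centralizer $Z$ of $A$ meets every component of every $P_I$, and it acts on $\cM$ through a finite group. By van Est's theorem, the $P_I$-invariant forms on $\XX(P_{i_0})$ compute the continuous cohomology of $P_I/P_{i_0}^\ell$. This equals the continuous cohomology of a Levi subgroup, because a central element of the latter dilates the unipotent radical. So restriction to the $S_I$, followed by integration over the simplices, gives a ring isomorphism $H^\pt(\cI)\cong H^\pt(\cM^Z)$ \cite{du}. We thus obtain a ring homomorphism
\[
\varepsilon:H^\pt(\cM^Z)\to H^\pt(X^\bb;\RR).
\]
We also write $\tilde f$ for $\varepsilon(\tilde f)$. An \emph{additive class} of $R_\RR$ will mean a linear combination of additive classes of the factors $\check\XX_\sigma$.

\begin{proposition}\label{prop:model}
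The $I$-component of the cocycle in $\cM^Z_\CC$ defined by \eqref{eq:simp} depends only on the image of $f$ in $R_{i_0}$. In particular, $\gp$ factors through $R$. If $q$ is additive, then this cocycle is
\[
\tilde q+\ii\,y(q),\qquad\text{where}\quad y(q):=(\beta_{ij}(q))_{i<j}\in\cL^Z
\]
has simplicial degree one.
\end{proposition}
\begin{proof}
Put $u_j=t_j+\dots+t_n$. On $\Delta^n\times S_I$ we have $\xi=\sum_{j\ge1}u_j(\bar e_{i_j}-\bar e_{i_{j-1}})$. The groups $G_{i_0i_1},\dots,G_{i_{n-1}i_n},G_{i_n}$ commute. So by \eqref{eq:cayley} the connection is the sum of the connections $\kappa(\eta_\fk+u_j\vartheta)$ on the cones and the invariant connection on $\XX_{i_n}$. By \eqref{eq:beta} and the remarks after it, the Chern form depends only on the image of $f$ in
\[
H^\pt(\check\XX_{i_0i_1})\otimes\dots\otimes H^\pt(\check\XX_{i_{n-1}i_n})\otimes R_{i_n}.
\]
This proves the first assertion. For additive $q$ of degree $2k$ the Chern form is
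\[
q|_{\check\XX_{i_n}}+\ii\sum_jw_k(u_j)\,du_j\wedge\beta_{i_{j-1}i_j}(q).
\]
Its integral over $\Delta^n$ is $q|_{\check\XX_{i_0}}$ for $n=0$, is $\ii\beta_{i_0i_1}(q)$ for $n=1$, and is zero for $n\ge2$.
\end{proof}

\begin{corollary}\label{cor:rel}
We have $y_{k,\sigma}=0$ for $k\notin\cE$, and $\sum_\sigma y_{1,\sigma}=0$. A monomial $u$ of length $m$ in the $y_{k,\sigma}$ is zero if $m>s$. If $m\le s$, then $u\tilde f=u\gp(f)=0$ for every $f$ in the kernel of $R\to R_m$.
\end{corollary}
\begin{proof}
The first assertion holds for the cocycle. A product $y(q_{k_1,\sigma_1})\cdots y(q_{k_n,\sigma_n})$ has a nonzero $I$-component only if $i_j-i_{j-1}\ge\ell(k_j)$ for all $j$, and then $i_n\ge m$. Together with Proposition \ref{prop:model} this gives the last two assertions.

The form $\sum_\sigma\beta_{ij}(q_{1,\sigma})$ is a multiple of $d\log|\det|$, the determinant being taken on $\fu_{ij}^+$. This determinant is a rational character, so the form is exact on $\mathsf X_1$. Hence $\sum_\sigma y_{1,\sigma}$ comes from $H^2(|\pi_0\mathsf X_\pt|;\RR)$. That group is zero, since $|\pi_0\mathsf X_\pt|$ is a cone with vertex $G$.
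\end{proof}

\section{Weights and independence}

\subsection*{The imaginary parts have weight zero}
\begin{proposition}\label{prop:w0}
The image $\varepsilon H^\pt(\cL^Z)$ is contained in $W_0H^\pt(X^\bb;\RR)$.
\end{proposition}
\begin{proof}
For $P\le Q$, let $C(Q/P)$ be the quotient of $\XX(P)$ by the connected centralizer of the center of $R_u(Q)$. It is equivariantly isomorphic to the cone of $Q$ relative to $\XX(P)$; for a standard pair it is $C_{ij}$. The manifolds $\mathsf C_n=\G\bs\bigsqcup C(Q_n/Q_0)$ have aspherical components and form a quotient of $\mathsf X_\pt$. As before, invariant simplicial forms on $\mathsf C_\pt$ compute $H^\pt(\cL^Z)$. So it suffices to show that $X^\bb\to|\mathsf C_\pt|$ pulls back every class into $W_0$. We allow repetitions in the chains, which does not change homotopy types.

Choose a semi-simplicial proper hypercovering $\tilde X_\pt\to X^\bb$ by smooth projective varieties. By blowing up at each stage of its construction, we arrange that $\tilde X_p$ carries a simple normal crossing divisor, and that the face maps and the augmentation send strata into strata. Let $\Sigma_p$ be the poset of strata of $\tilde X_p$.

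Choose regular tubular neighborhoods $V_\tau$ of the strata $\tau\in\Sigma_p$. So an intersection of some of them is nonempty only if these strata form a chain, and it is then connected. By induction on $p$ we take them so small that each face map sends $V_\tau$ into the neighborhood of the stratum that receives $\tau$. We likewise ask that the augmentation send $V_\tau$ into the image of the appropriate $U_Q$. For a chain $\tau_0\le\dots\le\tau_n$, with $\tau_n$ the deepest, we get a map
\[
V=V_{\tau_0}\cap\dots\cap V_{\tau_n}\to\mathsf C_n,
\]
and these maps are compatible with the face maps in both $p$ and $n$.

We claim that this map is trivial on fundamental groups. A loop in $V$ can be moved into the open stratum of its component of $\tilde X_p$, which maps to the image of some $\XX(P)$. The monodromy $\gamma\in\G$ of the loop then stabilizes a chain $P\le Q_0\le\dots\le Q_n$. In $V_{\tau_n}$ minus the divisor, the product of the meridians around all branches through $\tau_n$ is central. Its monodromy on $\XX(P)$ is $\exp N$, with $N$ in the open cone $C(Q_n/P)$. Indeed, this product is the boundary of a punctured disk with limit in the stratum of $Q_n$. The disk extends to a toroidal compactification of the stratum of $P$, where it meets the toric stratum of a polyhedral cone whose relative interior lies in $C(Q_n/P)$ and contains $N$ \cite[Ch.~III]{amrt}. So $\gamma$ fixes a point of $C(Q_n/P)$. By neatness it acts trivially on this cone, and hence on its quotient $C(Q_n/Q_0)$. This proves the claim.

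Replace each $\mathsf C_n$ by its fundamental groupoid. By the claim, the functor from the fundamental groupoid of $V$ factors uniquely through its quotient with trivial automorphism groups, and that quotient is contractible. Hence $|\tilde X_\pt|\to|\mathsf C_\pt|$ factors up to homotopy through the realization of $p\mapsto|\Sigma_p|$. Each component of $\Sigma_p$ has a least element, so this realization is equivalent to $|\pi_0\tilde X_\pt|$. The classes that come from $|\pi_0\tilde X_\pt|$ make up $W_0$ \cite{de}.
\end{proof}

\subsection*{The imaginary parts do not vanish}
Put $P=P_s$ and $a=a_s$. Let $P^1$ be the identity component of the kernel of $|\det|$ on $\fu^+_{0s}$. Then $\G\cap P^1$ is a lattice in $P^1$. Let $C^1\subseteq C_{0s}\subseteq\XX$ be the orbit of $x$ under the identity component of $P^1\cap L_{0s}$.

\begin{proposition}\label{prop:nonzero}
If $q\in R^{2k}_\RR$ and $\beta_{0s}(q)|_{C^1}\ne0$, then $\im\gp(q)\neq0$.
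\end{proposition}
\begin{proof}
Let $\xi=\sum\phi_Q\xi_Q$, and let $\tau$ be the imaginary part of the transgression form along the path $\nabla^{u\xi}$, $0\le u\le1$. Then $d\tau=\im q(\nabla^\xi)$. Suppose that $d\tau=d\psi$ with $\psi$ basic. Then $\omega=\tau-\psi$ is a closed $(2k-1)$-form on $X$.

The form $\omega$ and its covariant derivatives are bounded. Indeed, $\xi_Q$ and $\rho_Q$ are equivariant for the transitive group of isometries $Q$. Moreover $X^\bb$ is compact, and locally on it $\psi$ and the $\phi_Q$ are pulled back from relatively compact subsets of boundary components. We regard $\omega$ as a bounded, uniformly continuous function $\G\bs G\to\wedge^{2k-1}(\fg/\fk)^*$.

Average $p^*\omega$ over $p\in(\G\cap P^1)\bs P^1$, with total mass one. Then pull the result back along the map $C^1\to\XX$, $z\mapsto\exp(ta)z$. We get an invariant form $\omega_t$ on $C^1$. Since $\omega$ is closed, $d\omega_t/dt$ is the differential of an invariant form on the symmetric space $C^1$, and hence is zero. So $\omega_t$ is independent of $t$. Its value at $x$ is the restriction of $\int\omega(p\exp(ta))\,dp$ to $T_xC^1$.

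Let $t\to+\infty$. For fixed $p$, the point $p\exp(ta)x$ tends to a point of $\XX(P)$. Near that point $\xi=\xi_P$, because $P$ is maximal in $\mathscr P$. Also $\psi$ vanishes there along the translates of $C^1$, since $\rho_P$ is constant on them. By \eqref{eq:beta} the integrand is eventually equal to $\beta_{0s}(q)|_{C^1}$. Dominated convergence gives $\omega_t=\beta_{0s}(q)|_{C^1}$.

Now let $t\to-\infty$. The flow $\exp(ta)$ on $\G\bs G$ is ergodic by Moore's theorem. So for almost all $g\in G$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\omega(g\exp(-ta))\,dt=\int_{\G\bs G}\omega ,
\]
the measure being normalized. The right side is $K$-invariant and of odd degree, and hence is zero. The set of $g$ for which the limit is zero is stable under right multiplication by $\exp(\RR a)$. By uniform continuity it is also stable under the unipotent radical $N^-$ opposite to $P$, which the flow contracts. As $P^1\exp(\RR a)N^-$ is open in $G$, Fubini's theorem shows that this set contains almost all $p\in P^1$. Dominated convergence now gives $\omega_t=0$, a contradiction.
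\end{proof}

\subsection*{There are no further relations}
Let $\mathsf Y$ be the real vector space with generators $y_{k,\sigma}$ ($k\in\cE$) and the single relation $\sum_\sigma y_{1,\sigma}=0$. We grade $\mathsf S=\Sym(\mathsf Y)$ by length.

\begin{proposition}\label{prop:indep}
The map $\bigoplus_{m\le s}\mathsf S_m\otimes R_m\otimes\CC\to H^\pt(X^\bb;\CC)$, $u\otimes f\mapsto u\gp(f)$, is injective.
\end{proposition}
\begin{proof}
The map is well defined by Corollary \ref{cor:rel}. The results proved so far apply to the groups $G_{ij}$ and to the restrictions of the $q_{k,\sigma}$, which are additive. So we have a homomorphism $\mathsf S\to H^\pt(X_{ij}^\bb;\RR)$ that kills the elements of length $>j-i$. We first show, by induction on $m=j-i$, that it is injective on $\mathsf S_{\le m}$.

Let $u\in\mathsf S_{\le m}$ be in the kernel and homogeneous for the cohomological degree. By Lemma \ref{lem:restr} and additivity, restriction to $X_{i,i+b}^\bb\times X_{i+b,j}^\bb$ is induced by the coproduct of $\mathsf S$ for which $\mathsf Y$ is primitive. By induction, the coproduct of $u$ vanishes in $\mathsf S_{\le b}\otimes\mathsf S_{\le m-b}$ for $0<b<m$. It follows that $u\in\mathsf S_m$ and that $u$ is primitive; for $m=1$ this is clear. So $u=\sum_\sigma c_\sigma y_{k,\sigma}$ with $\ell(k)=m$. The restrictions of the $\beta_{ij}(q_{k,\sigma})$ to the hypersurface $C^1$ of $C_{ij}$ are linearly independent for $k\ge2$. For $k=1$ their only relation is that they add up to zero. Proposition \ref{prop:nonzero} therefore gives $u=0$.

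Now suppose that $\sum_uu\gp(f_u)=0$, where $u$ runs over a monomial basis of $\mathsf S_{\le s}$ and $f_u\in R_\CC$. Fix $m$ and pull back along $\iota_m$. On the first factor, divide by the ideal $F^1$. This kills the Goresky-Pardon classes of positive degree and is injective on $W_0$, which contains the classes $u$ by Proposition \ref{prop:w0}. On the second factor, pull back to a toroidal resolution. This kills the imaginary parts, since the pull-backs of the Goresky-Pardon classes are rational. It is injective on $\gp(R_{m,\CC})$, by Mumford's proportionality theorem \cite{mu} and Poincar\'e duality for $R_m$. We find that
\[
\sum_uu\otimes f_u|_{\check\XX_m}=0\quad\text{in}\quad H^\pt(X_{0m}^\bb;\CC)\otimes R_m .
\]
By the first part, $f_u|_{\check\XX_m}=0$ for every $u$ of length $m$.
\end{proof}

\section{Rational structures and regulators}\label{sect:rat}

\subsection*{A rational structure on the model}
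We use the theorem of Borel and Yang \cite[Theorem 2.1]{by}: if $M$ is a simply connected semisimple $\QQ$-group, then $H^\pt_{\rm cont}(M(\RR);\RR)\to H^\pt(M(\QQ);\RR)$ is an isomorphism.

For a $\QQ$-torus $T$, let $\Lambda(T)$ be the group generated by the integral units in $T(\RR)^0$ and the elements $\lambda(2)$, where $\lambda$ runs over the rational cocharacters. By the unit theorem it is a cocompact lattice in $T(\RR)^0$. For a connected $\QQ$-group $H$, let $\Lambda(H)$ consist of the elements of $H(\QQ)\cap H(\RR)^0$ whose image in the largest torus quotient $T$ lies in $\Lambda(T)$. This is a functor of $H$.

\begin{lemma}\label{lem:by}
Let $H=N\rtimes M$ be a Levi decomposition of a connected $\QQ$-group, and suppose that a central rational cocharacter of $M$ has only positive weights on $N$. Let $\Lambda$ be the image of $\Lambda(H')$ under a surjection $H'\to H$ of connected $\QQ$-groups. Then $H^\pt_{\rm cont}(H(\RR)^0;\RR)\cong H^\pt(\Lambda;\RR)$.
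\end{lemma}
\begin{proof}
The group $\Lambda$ contains $N(\QQ)$, the image of $M^{\rm sc}(\QQ)$, and a subgroup $\Delta$ of finite index in $\Lambda(T)$, where $T$ is the connected center of $M$. These generate a normal subgroup $\Lambda_0$, and $\Lambda/\Lambda_0$ is an abelian torsion group. An element of $\Delta$ acts on $H_j(N(\QQ);\QQ)=H_j(\operatorname{Lie}N)$, $j>0$, without eigenvalue $1$. So $\Lambda_0$ has the real cohomology of $M^{\rm sc}(\QQ)\times\Delta$, which by \cite{by} is the continuous cohomology of $H(\RR)^0$. As $\Lambda\subseteq H(\RR)^0$ acts trivially on the latter, the lemma follows.
\end{proof}

So $\cM_I$ is the real cohomology of the Borel construction of $\Lambda(H_I)$ on $S_I$, and $H^\pt(\cM)$ is that of the semi-simplicial space formed by these Borel constructions. This gives $H^\pt(\cM)$ a $\QQ$-structure. The same goes for $\cL$ and for any similar diagram of reductive $\QQ$-groups and their symmetric spaces. These structures respect products, the filtration by simplicial degree, and maps induced by morphisms of diagrams. We do not claim that the grading by simplicial degree is rational.

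\begin{proposition}\label{prop:compare}
The map $\varepsilon$ takes rational classes to rational classes.
\end{proposition}
\begin{proof}
Let $T_i$ be the largest torus quotient of $P_i$. As $G$ is simply connected, the largest torus quotient of $P_I$ is $T_I=\prod_{i\in I}T_i$, and the kernel is an extension of a simply connected semisimple group by a unipotent group. So this kernel has connected real points and finite Galois cohomology over $\QQ$ \cite[Ch.~6, 7]{pr}. In particular, the image of $P_I(\QQ)$ has finite index in $T_I(\QQ)$.

A \emph{marking} of a conjugate $Q$ of $P_i$ is a point over $Q$ of the $G(\QQ)$-set
\[
G(\QQ)\times_{P_i(\QQ)}\big(T_i(\QQ)/\Lambda(T_i)\big).
\]
Consider the groupoid of chains $Q_0<\dots<Q_n$ of type $I$ with all members marked. Its morphisms are the elements of $G(\QQ)$ that take one marked chain to another, modulo $Q_0^\ell$. Let $\cB_I$ be the Borel construction of this groupoid on the spaces $\XX(Q_0)$. The $\cB_I$ form a semi-simplicial space $\cB$.

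Each $\cB_I$ has finitely many components. Each component is a classifying space for the image of $\Lambda(P_I)$ in $P_I/P_{i_0}^\ell$, and so has real cohomology $\cM_I$ by Lemma \ref{lem:by}. The abelian group $\prod_iT_i(\QQ)$ acts on $\cB$ by changing the markings. It permutes the components of $\cB_I$ transitively, and the stabilizer of a component acts on its cohomology through conjugation by $P_I(\QQ)$, which is dense in $P_I(\RR)$. So the action on $H^\pt(\cB_I;\RR)$ is through a finite group, with invariants $\cM_I^Z$. It follows that invariant forms identify $H^\pt(\cI)$ with the generalized eigenspace of the trivial character in $H^\pt(\cB;\RR)$. This subspace is defined over $\QQ$.

The injection $H^\pt(\cI)\to H^\pt(\cM)$ is induced by the evident map to $\cB$ from the Borel constructions of the $\Lambda(H_I)$. Hence a class in $H^\pt(\cI)$ is rational as soon as its image in $H^\pt(\cM)$ is. Finally, by Chevalley's theorem on units we can shrink $\G$ so that every $\G\cap Q$ fixes the markings of $Q$. A $\G$-equivariant choice of markings then defines, up to weak equivalence, a map $\mathsf X_\pt\to\cB$. This map induces $H^\pt(\cI)\to H^\pt(|\mathsf X_\pt|;\RR)$, which is therefore defined over $\QQ$.
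\end{proof}

\subsection*{The real parts}
\begin{proposition}\label{prop:real}
For $f\in R$, the class $\tilde f\in H^\pt(\cM)$ is rational.
\end{proposition}
\begin{proof}
We use induction on $s$, and for given $s$ we treat first the groups of tube type, those with $G=G_{0s}$. Let $\cM^{(m)}$ and $\cL^{(m)}$ be the quotients of $\cM$ and $\cL$ formed by the $I\subseteq\{0,\dots,m\}$. We show by induction on $m$ that $\tilde f$ is rational in $H^\pt(\cM^{(m)})$. For $m=0$ it is a characteristic class of a bundle over $B\Lambda(G)$, and so is rational.

The inclusion $G_{0m}\times G_m\to G$ gives a morphism of diagrams, and hence a map $\cM^{(m)}\to\cM(G_{0m})\otimes R_m$. We claim that
\begin{equation}\label{eq:detect}
H^\pt(\cM^{(m)})\to H^\pt(\cM^{(m-1)})\oplus\big(H^\pt(\cM(G_{0m}))\otimes R_m\big)
\end{equation}
is injective. A linear section of the surjection $R\to R_m$ splits all the maps $R_j\to R_m$, $j\le m$, compatibly. So
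\[
\cM^{(m)}=\mathcal N\oplus(\cL^{(m)}\otimes R_m),\qquad \cM^{(m-1)}=\mathcal N\oplus(\cL^{(m-1)}\otimes R_m)
\]
as complexes, where $\mathcal N$ is the sum of the $\cL_I\otimes\ker(R_{i_n}\to R_m)$. The projection of $\cM^{(m)}$ onto $\cL^{(m)}\otimes R_m$ factors through $\cM(G_{0m})\otimes R_m$. This proves the claim.

The map \eqref{eq:detect} is defined over $\QQ$, and the second component of the image of $\tilde f$ is $\sum\tilde f'\otimes f''$. So the induction hypotheses apply, unless $m=s$ and $G$ is of tube type.

In that case, let $c$ be the $\QQ$-automorphism of $G$ that is $1$ on $\fl_{0s}$ and $-1$ on $\fu_{0s}^\pm$. On the tube domain it is $z\mapsto-\bar z$. It fixes $x$ and acts on our diagram. Since it exchanges $\fp^+$ and $\fp^-$ and fixes $a_s$, formula \eqref{eq:cayley} gives $c\kappa=\kappa\Theta$ on $\fl_{0s}$. So $\frac12(q_{k,\sigma}-c^*q_{k,\sigma})$ has the same nonzero Borel form as $q_{k,\sigma}$. By Lemma \ref{lem:gens}, these $c$-odd classes generate $R$. We may therefore assume that $c^*f=-f$.

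The kernel of $\cM\to\cM^{(s-1)}$ consists of the terms with $i_n=s$. On these $c$ acts trivially, because $G_s$ is trivial. So the $c$-odd part of $H^\pt(\cM)$, a rational subspace that contains $\tilde f$, injects into $H^\pt(\cM^{(s-1)})$. The image of $\tilde f$ there is rational, and hence so is $\tilde f$.
\end{proof}

\subsection*{The imaginary parts}
Fix $k\in\cE$ and put $L=L_{0s}$. It is the restriction of scalars of an $\sF$-group $L'$.

\begin{lemma}\label{lem:reg}
The forms $\beta_{0s}(q_{k,\sigma})$ span a subspace of $H^{2k-1}(\Lambda(L);\RR)$ that is defined over $\QQ$. For $k\ge2$, its rational dual is $(K_{2k-1}(\cO_\sE)\otimes\QQ)^\chi$, with $\sE$ and $\chi$ as in Theorem \ref{thm:main}. For $k=1$ it is $(\cO_\sF^\times\cdot2^\ZZ)\otimes\QQ$. In both cases $\beta_{0s}(q_{k,\sigma})$ is a nonzero rational multiple of $b_\tau$, where $\tau$ extends $\sigma$.
\end{lemma}
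\begin{proof}
For $k=1$ this is the unit theorem, applied to a nontrivial $\sF$-character of $L'$. Let $k\ge2$. The $\Theta$-odd indecomposables in $H^{2k}(BL'_{\bar\sF};\QQ)$ form a line. The Galois group of $\sF$ acts on it by a character $\chi$ of order $\le2$, which is trivial if $L'$ is split. Let $\sE$ be the field of $\chi$.

Choose a rational linear combination $V$ of representations of $L'$, defined over a finite Galois extension $\sE'\supseteq\sE$ of $\sF$, such that $\ch_k(V)$ spans this line. It induces a map
\[
V_*:H_{2k-1}(\Lambda(L);\QQ)\to K_{2k-1}(\sE')\otimes\QQ,
\]
where we view the target as the indecomposables of $H_{2k-1}(\GL(\sE');\QQ)$. Beilinson's regulator is given by the Cheeger-Simons Chern character of the universal flat bundle \cite{dhz,bu}. The imaginary part of that class is the transgression from a unitary connection to the flat one. So by \eqref{eq:beta}, $b_\tau V_*$ is up to sign the Borel form of $\ch_k(V^\tau)$, for every $\tau:\sE'\to\CC$ over $\sigma$. This is a nonzero rational multiple of $\beta_{0s}(q_{k,\sigma})$, and it is multiplied by $\chi(g)$ when $\tau$ is replaced by $\tau g$.

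By Borel's theorem \cite{bo,bu}, the $b_\tau$ embed $K_{2k-1}(\sE')\otimes\RR$ in $\RR^{\operatorname{Hom}(\sE',\CC)}$. Hence $V_*$ takes its values in the $\chi$-eigenspace, and this eigenspace has dimension at most $[\sF:\QQ]$. The $[\sF:\QQ]$ forms $\beta_{0s}(q_{k,\sigma})$ are linearly independent. So $V_*$ maps onto the eigenspace, and these forms span its real dual. It remains to recall that rational $K$-groups satisfy Galois descent, and that those of $\sE$ and $\cO_\sE$ agree in this degree.
\end{proof}

\begin{proposition}\label{prop:imag}
The span of the $y(q_{k,\sigma})$ in $H^{2k}(\cL)$ is defined over $\QQ$, and $y(q)\mapsto\beta_{0s}(q)$ identifies it over $\QQ$ with the space of Lemma \ref{lem:reg}.
\end{proposition}
\begin{proof}
Taking the part of simplicial degree one defines a map
\[
H^{2k}(\cL)\to\bigoplus_{i<j}H^{2k-1}(\Lambda(L_{ij});\RR).
\]
It is an edge map of the spectral sequence of our diagram, and so is defined over $\QQ$. It is injective on the classes of pure simplicial degree one. It takes $y(q)$ to the family of restrictions of $\beta_{0s}(q)$. By Lemma \ref{lem:reg}, it therefore suffices to find a rational subspace of $H^{2k}(\cL)$ that has pure simplicial degree one and contains the $y(q_{k,\sigma})$.

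The involution $\Theta$ is a rational automorphism of the diagram of cones. It acts on invariant forms by the parity of their degree. So its $(-1)$-eigenspace in $H^{2k}(\cL)$ is the part of odd simplicial degree. This settles the cases $s\le2$ and $k=1$.

Let now $s\ge3$ and $k\ge2$. By the coordinatization theorem \cite{ja}, the Jordan algebra $\fu^+_{0s}$ consists of the Hermitian $s\times s$ matrices, relative to a diagonal form, over an algebra $D$ with involution. Either $D$ is associative, or $s=3$ and $D$ is an octonion algebra.

In the octonion case $k$ is $5$ or $9$. Restrict to the diagram of cones of the subalgebra of matrices over $\sF$. This restriction is rational and preserves the simplicial degree. It kills $y(q_{k,\sigma})$, because the cone of real symmetric $3\times3$ matrices has dimension $6<2k-1$. It is injective in simplicial degree $3$. Indeed, the two diagrams have the same term for $I=\{0,1,2,3\}$, and the face maps have the same image in it, since only the forms $d\log|\det|$ survive restriction from a Lorentz cone to a flat. So the $\Theta$-odd part of the kernel of this restriction is a subspace as required.

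In the associative case, $C_{ij}$ is the cone of positive Hermitian matrices of size $j-i$ over $D\otimes\RR$. We may replace $L_{ij}$ by $\GL_{j-i}(D)$ without changing the rational structure, for both diagrams map to the diagram formed by the images of the $\GL_{j-i}(D)$ in $\GL(\fu_{0s}^+)$. The new diagram makes sense for every $s$. The cocycles $y(q_{k,\sigma})$ extend to all these diagrams, being multiples of the Borel forms of standard representations.

Let $B_m$ be the dual of the space of invariant forms on the cone of size $m$. Block sum makes $B=\bigoplus_{m\ge0}B_m$ a graded commutative algebra. Let $z\in B_1$ be the class of a point, and let $B\to\RR[z]$ be the projection onto homological degree zero. The dual of $\cL$ is the part of size $s$ of the normalized bar complex $\bigoplus_n\RR[z]\otimes B_{>0}^{\otimes n}\otimes\RR[z]$, and increasing $s$ amounts to multiplying by $z$ on the right. Localization is exact, so the direct limit over $s$ of its homology is
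\[
\Tor^{B_\infty}(\RR,\RR),\qquad B_\infty=\varinjlim B_m .
\]
Here $B_\infty$ is an exterior algebra on generators dual to the Borel forms \cite{bo}. So this $\Tor$ algebra is generated by $\Tor_1$.

The maps $g\mapsto g\otimes1_2$ define a rational morphism from the diagram for $s$ to the diagram for $2s$. In the limit it acts by $2$ on the generators of $B_\infty$, and hence by $2^n$ on $\Tor_n$. So in the limit the grading by simplicial degree is rational. The restriction of the part of simplicial degree one to our diagram is a subspace as required.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
By Propositions \ref{prop:model}, \ref{prop:compare} and \ref{prop:real}, $\gp$ factors through $R$, the classes $\tilde f$ are rational, and
\[
\gp(q_{k,\sigma})=\tilde q_{k,\sigma}+\ii\,y_{k,\sigma}.
\]
Assertion (ii) follows from Corollary \ref{cor:rel} and Propositions \ref{prop:w0}, \ref{prop:indep}, \ref{prop:compare} and \ref{prop:imag}. Classes of weight zero and positive degree vanish on the smooth variety $X$, so $\tilde f$ lifts the characteristic class of $f$. Assertion (iv) follows from Lemma \ref{lem:reg} and Proposition \ref{prop:imag}. For $k=1$, dividing by $\sum_\sigma y_{1,\sigma}$ replaces $\cO_\sF^\times\cdot2^\ZZ$ by $\cO_\sF^\times$ in the dual.

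The complexification of a rational subalgebra is stable under conjugation. So $\cH$ is generated by $Y$ and the $\tilde q_{k,\sigma}$. By Corollary \ref{cor:rel}, both $u\otimes f\mapsto u\tilde f$ and $u\otimes f\mapsto u\gp(f)$ map $\bigoplus_m\Sym(Y)_m\otimes R_m\otimes\CC$ onto $\cH_\CC$. The second map is injective by Proposition \ref{prop:indep}. Hence so is the first, by counting dimensions. The summand $m=0$ gives the injectivity in (i).

Modulo $W_0$, the $\tilde q_{k,\sigma}$ are rational classes in $F^k$ of a mixed Hodge structure of weights $\le2k$. So together with $Y_k$ (taken to be zero if $k\notin\cE$) they span a mixed Hodge substructure. Its complexification is the sum of $Y_{k,\CC}$, of type $(0,0)$, and the span of the $\gp(q_{k,\sigma})$, of type $(k,k)$. The algebra $\cH$ is a quotient of the symmetric algebra on the sum of these substructures. The description of its filtrations in (iii) follows by strictness. \qed

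\section{Rationality of the lifts and the case of $\cA_g$}\label{sect:appl}

\subsection*{The questions of Goresky-Pardon and Looijenga}
\begin{corollary}\label{cor:delta}
There is a derivation $\delta$ of $\cH_\RR$ with $\delta\tilde q_{k,\sigma}=y_{k,\sigma}$ and $\delta Y=0$, and $\gp(f)=\exp(\ii\,\delta)\tilde f$. For $f\in R$ the following are equivalent: $\gp(f)$ is rational; $\gp(f)$ is real; $\delta\tilde f=0$. All Goresky-Pardon classes are rational if and only if $\sF=\QQ$ and $C_{0s}$ is a half-line or a Lorentz cone of odd dimension.
\end{corollary}
\begin{proof}
The two presentations of $\cH_\CC$ in the preceding proof have the same relations. So there is a unipotent algebra automorphism that fixes $Y$ and takes $\tilde f$ to $\gp(f)$. Its logarithm is $\ii\,\delta$. The algebra $\cH$ is graded by the polynomial degree in $Y$, and $\delta$ raises this degree by one. So if $\gp(f)$ is real, then $\delta\tilde f=0$, and in that case $\gp(f)=\tilde f$ is rational. Finally, $Y=0$ means that $\sF=\QQ$ and $\cE=\{1\}$.
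\end{proof}

\begin{corollary}
Let $G$ be the restriction of scalars of $\mathrm{Sp}_4$ from a real quadratic field. Then there is an automorphic bundle for which the real part of the Goresky-Pardon lift of $c_2$ is not rational.
\end{corollary}
\begin{proof}
Take the sum of two copies of the line bundle with class $q=q_{1,\sigma}$. Let $\epsilon>1$ be a fundamental unit. By Theorem \ref{thm:main}(iv), $y_{1,\sigma}=(\pi^{-1}\log\epsilon)\,y$ for a generator $y$ of $Y_1$. As $\ell(1)=1$ and $s=2$, we have $y^2\ne0$. Now
\[
\re\gp(q^2)=\tilde q^{\,2}-(\pi^{-1}\log\epsilon)^2y^2,
\]
and $\pi^{-1}\log\epsilon$ is transcendental by the Gelfond-Schneider theorem.
\end{proof}

\subsection*{The stable classes in finite genus}
For $\cA_g$ we have $\sF=\QQ$ and $s=g$. The set $\cE$ consists of the odd $k\le g$, and $\ell(k)=k$. We have $Y_1=0$, and for the other $k\in\cE$ the space $Y_k$ is a line; let $y_k$ be a generator. Let $\lambda_j$ be the Chern classes of the Hodge bundle, with $\lambda_0=1$.

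\begin{corollary}
For every $g$, the image of the stable cohomology in $H^\pt(\cA_g^\bb;\QQ)$ is the quotient of $\QQ[\tilde\lambda_1,\tilde\lambda_2,\dots;y_3,y_5,\dots]$ by the homogeneous parts of $(\sum_j\tilde\lambda_j)(\sum_j(-1)^j\tilde\lambda_j)=1$ and by the relations
\[
y_{k_1}\cdots y_{k_n}\tilde\lambda_j=0\qquad(n,j\ge0,\quad k_1+\dots+k_n+j>g).
\]
In particular, the Tate extension of \cite[Theorem 5.1]{lo} in degree $4r+2$ injects into $H^{4r+2}(\cA_g^\bb;\QQ)$ if and only if $g\ge2r+1$.
\end{corollary}
\begin{proof}
By \cite{cl} the stable cohomology is a polynomial algebra with one generator of degree $2$ and two generators in each degree $4r+2\ge6$. The classes $\tilde q_k$ and $\im\gp(q_k)$ are compatible with stabilization by Lemma \ref{lem:restr}. They are algebraically independent in the limit by Theorem \ref{thm:main}, and so they generate. The image is therefore $\cH$. Now $R_m$ is the cohomology ring of the Lagrangian Grassmannian of genus $g-m$. It is defined by the first set of relations and the vanishing of the $\lambda_j$ with $j>g-m$. So the presentation is a restatement of Theorem \ref{thm:main}(iii).
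\end{proof}

\begin{cremarks}
For $g=3$ the algebra $\cH$ is the cohomology of the Lagrangian Grassmannian plus the line spanned by $y_3$, which agrees with \cite[Theorem 1.19]{bcgp}. For $g=5$, the kernel of its restriction to genus $4$ has in degree $10$ the basis $\tilde\lambda_5$, $y_3\tilde\lambda_2$, $y_5$. These have weights $10$, $4$, $0$, which are the weights of $H_c^{10}(\cA_5)$ found in \cite{jp}.

Theorem \ref{thm:main} describes $\cH$ completely, but says nothing about the rest of $H^\pt(X^\bb)$, and it does not address integrality. Parts (iii) and (iv) suggest that $\cH$ is the realization of a mixed Artin-Tate motive inside the motive of $X^\bb$. We have not constructed such a motive.
\end{cremarks}

\end{document}
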